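# Finite generation of cohomology for central and abelian extensions of Hopf algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Etingof–Ostrik conjecture asserts that every finite-dimensional Hopf algebra has finitely generated cohomology. We prove that this property is preserved by arbitrary central extensions, and by extensions whose kernel is a normal subgroup scheme. In positive characteristic we deduce the conjecture for all graded connected Hopf algebras, which removes cocommutativity from a 1981 theorem of Wilkerson. We also deduce it for their Drinfeld doubles, for their smash products with finite group schemes, and for all local quasitriangular Hopf algebras. By a separate argument we prove it for all abelian extensions.

## 1. Introduction

All Hopf algebras in this paper are finite-dimensional over a field $k$. For an augmented (dg) algebra $A$, write $\mathrm H(A)=\operatorname{Ext}^*_A(k,k)$.

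For a Hopf algebra $H$, Menichi [Me] studied $\mathrm H(H)$ as a Gerstenhaber subalgebra, and often a Batalin–Vilkovisky subalgebra, of the Hochschild cohomology $HH^*(H)$. These structures need no cocommutativity. The most basic question about the algebra that carries them is still open in that generality.

Say that $H$ **has fgc** if $\mathrm H(H)$ is a finitely generated algebra and $\operatorname{Ext}^*_H(k,M)$ is a finitely generated $\mathrm H(H)$-module for every finite-dimensional module $M$. Friedlander and Suslin [FS] asked whether this always holds, and Etingof and Ostrik [EO] conjectured that it does. See [Be] for the current status.

### Previous results

The conjecture is known for:

- finite groups (Golod, Venkov, Evens [Ev]);
- graded connected *cocommutative* Hopf algebras [Wi];
- all cocommutative Hopf algebras [FS] and Hopf superalgebras [Dr];
- small quantum groups [GK], and complex pointed Hopf algebras with abelian group of grouplikes [AAPW];
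- Drinfeld doubles of finite group schemes [Ne].

For a normal Hopf subalgebra $K\subset H$, put $H/\!\!/K=H/K^+H$. Andruskiewitsch and Natale [AN, Question 1.1] ask whether fgc for $K$ and $H/\!\!/K$ implies fgc for $H$. This is known when $K$ is semisimple [AAPW]. It is known for abelian extensions that are Morita equivalent to split ones [AN]. For smash products there are results that assume a suitable smooth deformation [AJ+] or the collapse of a spectral sequence [NWW].

### New results

Write $h\triangleright a=h_1aS(h_2)$. Call a normal Hopf subalgebra $K\subset H$ a **normal subgroup** if $K$ is cocommutative and $\triangleright:H\otimes K\to K$ is a coalgebra map. Thus $K$ is the group algebra of a finite group scheme, and conjugation respects its group structure.

**Theorem A.** *Let $K\subset H$ be either a central Hopf subalgebra or a normal subgroup. If $H/\!\!/K$ has fgc, then so does $H$.*

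Nothing else is assumed about the quotient or the extension. In particular, a counterexample to the conjecture of least dimension has no nontrivial central Hopf subalgebra and no nontrivial normal subgroup.

Call a Hopf algebra $B$ **biconnected** if both $B$ and $B^*$ are local algebras. Every graded connected Hopf algebra is biconnected.

**Theorem B.** *In characteristic $p>0$, the following have fgc.*

1. *Every biconnected Hopf algebra. The same holds for graded connected Hopf algebras defined using the Koszul sign rule.*
2. *Every bosonization $B\#L$, where $L$ has fgc and $B$ is a biconnected Hopf algebra in ${}^L_L\mathcal{YD}$ with trivial coaction. This includes $B\#kG$ for any finite group scheme $G$ acting on $B$ by Hopf automorphisms.*
3. *The Drinfeld double of every biconnected Hopf algebra.*
4. *Every local quasitriangular Hopf algebra.*

**Theorem C.** *Every abelian extension has fgc. That is, if $K\subset H$ is a commutative normal Hopf subalgebra and $H/\!\!/K$ is cocommutative, then $H$ has fgc.*

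For all these Hopf algebras, $HH^*(H)=\operatorname{Ext}_H^*(k,H_{\rm ad})$ is therefore a finitely generated algebra, finite over the Gerstenhaber subalgebra studied in [Me]. By B(3) and Taillefer's isomorphism (see [Me, §4]), the Gerstenhaber–Schack cohomology of a biconnected Hopf algebra is also finitely generated. We do not settle the conjecture in general.

### Method

The difficulty is to construct enough cohomology classes on $H$. Wilkerson uses Steenrod operations to make powers of a fibre class transgress, and noetherianity of the base to kill the transgressions. We keep his second idea. We replace the first by a dg model of $H/\!\!/K$ on which all the transgressions are explicit derivations.

Theorems A and B do not use [Ne]. Theorem C is deduced from the main theorem of [Ne] by absorbing the cocycle into a matrix algebra.

## 2. Preliminaries

In characteristic zero, the kernels in Theorems A and C are semisimple, and Lemma 2 below applies. The hypotheses of our theorems persist under field extension, and fgc descends along it [NWW, Lemma 3.1]. From §3 on we therefore take $k$ to have characteristic $p>0$, and throughout we take it algebraically closed.

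We use the following standard facts; see [Mo] for the Hopf algebra theory.

**(F1)** A Hopf algebra is free over each Hopf subalgebra. If $K'\subset K$ are both normal in $H$, then $K/\!\!/K'$ is a normal Hopf subalgebra of $H/\!\!/K'$ with quotient $H/\!\!/K$.

**(F2)** For $\eta\in\mathrm H(H)$ and $\phi\in\operatorname{Ext}_H^*(M,k)$, we have $\phi\circ(\eta\otimes M)=\pm\,\eta\circ\phi$. In particular $\mathrm H(H)$ is graded commutative. By duality, $H$ has fgc if and only if $\operatorname{Ext}^*_H(M,k)$ is a noetherian $\mathrm H(H)$-module for every finite-dimensional $M$.

**(F3)** Suppose $H$ has fgc and $H'\subset H$ is a Hopf subalgebra. Then $\operatorname{Ext}^*_{H'}(M,k)=\operatorname{Ext}^*_H(H\otimes_{H'}M,k)$ is finitely generated over $\mathrm H(H)$. So $H'$ has fgc.

**Lemma 1.** *Let $L$ have fgc. Let $F$ be a complex of $L$-modules whose homology vanishes in negative degrees and is finite-dimensional in each degree. Let $\eta_j:F\to F[m_j]$, for $1\le j\le t$ and $m_j>0$, be morphisms in the derived category. Suppose they induce commuting operators on $\bigoplus_b H_b(F)^*$ that make it a finitely generated module over the polynomial ring $P=k[\eta_1,\dots,\eta_t]$.*

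*Then $\operatorname{Ext}^*_L(F,k)$ satisfies the ascending chain condition on graded subspaces stable under $\mathrm H(L)$ and the $\eta_j$.*

*Proof.* The first-quadrant spectral sequence
$$E_2^{a,b}=\operatorname{Ext}^a_L(H_b(F),k)\Longrightarrow \operatorname{Ext}_L^{a+b}(F,k)$$
is $\mathrm H(L)$-linear and natural in $F$. The radical filtration of the $L$-module $H_*(F)$ is finite and $P$-stable. Its layers are finite sums of modules $\sigma\otimes X$, where $\sigma$ is simple and the graded dual $X^\vee$ is finitely generated over $P$.

Each such module contributes $\operatorname{Ext}_L^*(\sigma,k)\otimes X^\vee$, which is noetherian over $\mathrm H(L)\otimes P$. By the long exact sequences, $E_2$ is noetherian over this ring, and so is its subquotient $E_\infty$. The filtration of the abutment is finite in each degree, so the chain condition follows. ∎

The following consequence is the usual argument of Evens.

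**Lemma 2.** *Let $K\subset H$ be normal, and let $L=H/\!\!/K$ have fgc. Suppose there are even classes $\eta_1,\dots,\eta_t\in\mathrm H(H)$ of positive degree such that $\operatorname{Ext}_K^*(M,k)$ is finitely generated over $k[\eta_1,\dots,\eta_t]$ for every finite-dimensional $H$-module $M$. Then $H$ has fgc. In particular, this holds if $K$ is semisimple.*

*Proof.* Apply Lemma 1 to $F=L\otimes_H^{\mathbf L}M$, with the operators induced by $\eta_j\otimes M$. By (F1), the underlying complex of $F$ is $k\otimes^{\mathbf L}_KM$, whose homology has graded dual $\operatorname{Ext}_K^*(M,k)$. Also $\operatorname{Ext}^*_L(F,k)=\operatorname{Ext}^*_H(M,k)$. By (F2), the operators act on both of these by multiplication by $\eta_j$. ∎

## 3. The transgression theorem

Our dg algebras are augmented and lie in homological degrees $\ge0$. In a commutative dg algebra, odd elements are required to square to zero.

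For the second sentence of Theorem B(1) only, we allow an additional internal parity. The words "even" and "odd", and the sign rule, then refer to the sum of this parity and the homological degree. In that application all Hopf algebras are graded connected and the group scheme $G$ below is trivial. The arguments of §§2–3 apply unchanged with the usual Koszul signs.

### 3.1. Linear algebras

Let a finite group scheme $G$ act on a finite-dimensional commutative local algebra $K$, preserving the augmentation. Call $K$ **$G$-linear** if there exist

- a commutative dg $G$-algebra $E$,
- an equivariant map of augmented algebras $K\to E$, and
- a finite-dimensional $G$-submodule $U\subset E^+$ of odd cycles, all of one degree,

such that the following hold.

**(L1)** Each $E_n$ is free over $K$, and $E\otimes_Kk$ has finite-dimensional total homology.

**(L2)** The map $\Lambda(U)\to E$ is a quasi-isomorphism.

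**Lemma 3.** *The algebra $K$ is $G$-linear in each of the following cases.*

1. *$G$ is trivial and $K$ is a commutative local Hopf algebra.*
2. *$K=\operatorname{Sym}(V)/(v^p:v\in V)$ for a $G$-module $V$.*
3. *$K=kA$, where $A$ is an elementary abelian $p$-group on which $G$ acts by group automorphisms.*
4. *$G$ is trivial and $K=\Lambda(x)$, with $x$ of odd internal parity.*

*Proof.* In case 4, take $E=K$ and $U=kx$.

For the other cases, suppose that $K$ embeds equivariantly in a finite-dimensional algebra $K'=Q/(V')$ that is free over $K$. Here $Q$ is an augmented polynomial $G$-algebra, and $V'\subset Q^+$ is a submodule with a basis that is a regular sequence.

Let $\mathcal B=\bigoplus_n Q\otimes(Q^+)^{\otimes n}$ be the normalized bar resolution of $k$, with the shuffle product. Put
$$E=K'\otimes_Q\mathcal B,\qquad U=\{1\otimes[v]:v\in V'\}.$$
The homology algebra $\operatorname{Tor}^Q(K',k)$ is exterior on $\operatorname{Tor}_1^Q(K',k)\cong V'$, which gives (L2). The homology of $E\otimes_Kk$ is $\operatorname{Tor}^Q(K'\otimes_Kk,k)$. This is finite-dimensional because $Q$ is regular, which gives (L1).

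In case 1, $K=k[x_1,\dots,x_d]/(x_i^{p^{n_i}})$ by [Wa, §14.4], and we take $K'=K$. In case 2, take $K'=K$ and $Q=\operatorname{Sym}V$, and let $V'$ be the span of the $p$-th powers of elements of $V$.

In case 3, $G$ acts through a finite group. Embed $A$ in a permutation module $A'=\mathbb F_p[X]$. Then $K'=kA'=k[t_x:x\in X]/(t_x^p)$, where $t_x=x-1$. The group permutes the $t_x$, and $K'$ is free over $K$. ∎

A Hopf map $\pi$ is *cocentral* if $h_1\otimes\pi(h_2)=h_2\otimes\pi(h_1)$ for all $h$.

**Theorem 4.** *Let $K\subset H$ be a commutative local normal Hopf subalgebra. Suppose that the adjoint action on $K$ factors through a cocentral Hopf surjection $\pi:H\to kG$ with $\pi|_K=\varepsilon$, and that $K$ is $G$-linear. If $L=H/\!\!/K$ has fgc, then so does $H$.*

The proof occupies the rest of this section.

### 3.2. Reduction to a $p$-group of components

Let $\Pi=G/G^\circ$, and let $\Pi'$ be a Sylow $p$-subgroup. The cocentral surjection $H\to k\Pi$ gives an algebra grading $H=\bigoplus_{g\in\Pi}H_g$ by subcoalgebras. So $H'=\bigoplus_{g\in\Pi'}H_g$ is a Hopf subalgebra containing $K$, of index $[\Pi:\Pi']$.

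By (F3), $H'/\!\!/K\subset L$ has fgc. Hence $H'$ satisfies the hypotheses of the theorem, with $G$ replaced by the preimage of $\Pi'$. We claim that fgc for $H'$ implies fgc for $H$.

The module $C=\operatorname{Hom}_{H'}(H,k)$ contains the permutation module on the cosets of $\Pi'$, and equals it by dimension. The index is prime to $p$, so the unit $k\to C$ has a retraction. This induces a retraction of the restriction map,
$$\tau:\operatorname{Ext}^*_{H'}(M,k)=\operatorname{Ext}^*_H(M,C)\longrightarrow\operatorname{Ext}^*_H(M,k).$$
It satisfies $\tau(a\cdot\operatorname{res}\phi)=\tau(a)\phi$ for $a\in\mathrm H(H')$. Thus each $\mathrm H(H)$-submodule $X\subset\operatorname{Ext}^*_H(M,k)$ is recovered as
$$X=\tau\big(\mathrm H(H')\cdot\operatorname{res}X\big).$$
The ascending chain condition therefore descends from $H'$ to $H$.

From now on we assume that $\Pi$ is a $p$-group.

### 3.3. A tower of dg algebras

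Let $U[1]$ be $U$ with its degree raised by one, and let $\Gamma=\Gamma(U[1])$ be the divided power algebra. Its graded dual is $\operatorname{Sym}W$, where $W=U[1]^*$.

Choose a power $q$ of $p$ such that $f^q=0$ for all $f\in\mathcal O(G^\circ)^+$. Then $G^\circ$ acts trivially on the vector space $\{Y^q:Y\in W\}$, so $G$ acts on it through the $p$-group $\Pi$. Hence $W$ has a basis $Y_1,\dots,Y_d$ such that
$$Y_i^q\ \text{ is $G$-invariant modulo }\ \operatorname{span}(Y_1^q,\dots,Y_{i-1}^q).\tag{1}$$
Let $y_1,\dots,y_d$ be the dual basis of $U[1]$, and let $u_1,\dots,u_d$ be the corresponding basis of $U$.

Form the Tate construction [Ta]
$$T=E\otimes\Gamma,\qquad \partial y_i^{(a)}=u_i\,y_i^{(a-1)}.$$
This is a commutative dg $G$-algebra. The Koszul complex $\Lambda(U)\otimes\Gamma$ resolves $k$, so $T\to k$ is a quasi-isomorphism by (L2).

For $0\le i\le d$, let $\Gamma_i$ be the span of the monomials $y_1^{(a_1)}\cdots y_d^{(a_d)}$ with $a_1,\dots,a_i<q$. It is a subalgebra by Lucas' theorem. It is $G$-stable by (1), because it is the annihilator of the ideal $(Y_1^q,\dots,Y_i^q)$. So $T_i=E\otimes\Gamma_i$ is a dg $G$-subalgebra of $T=T_0$.

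The algebra $T$ is semifree over $T_i$, with basis the monomials $y_1^{(qb_1)}\cdots y_i^{(qb_i)}$. Computing Ext with this resolution shows that restriction to $E$ identifies
$$\mathrm H(T_i)=k[Y_1^q,\dots,Y_i^q]\ \subset\ k[Y_1,\dots,Y_d]=\mathrm H(E).\tag{2}$$

Now define
$$D_i=T_i\otimes_KH,\qquad (t\otimes h)(t'\otimes h')=t\,(\pi(h_1)t')\otimes h_2h'.$$
To see that this is well defined, consider the elements $\delta_x=x\otimes1-1\otimes x$, for $x\in K$, in the smash product $T_i\#H$. They commute with $T_i$, because $\pi|_K=\varepsilon$. They also satisfy $h\,\delta_x=\delta_{h_1\triangleright x}\,h_2$. So $\sum_x T_i\delta_xH$ is a two-sided dg ideal, and $D_i$ is the quotient by it.

We obtain maps of augmented dg algebras
$$H\longrightarrow D_d\subset\dots\subset D_1\subset D_0\xrightarrow{\ \simeq\ }L.$$
The last map is a quasi-isomorphism because $H$ is free over $K$. There are also compatible maps $T_i\to D_i$. The maps $K\to H\to D_d$ and $K\to E\to D_d$ coincide.

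### 3.4. Construction of the classes

Call a homogeneous even class $\eta\in\mathrm H(D_i)$ of positive degree **$i$-monic** if its restriction to $\Lambda(u_i)$ is nonzero. By (2), its restriction to $T_i$ is then a homogeneous polynomial in $Y_1^q,\dots,Y_i^q$ that contains a pure power of $Y_i$.

The next lemma is the main step.

**Lemma 5.** *Suppose $\mathrm H(D_{i-1})$ satisfies the ascending chain condition on homogeneous two-sided ideals. Then $\mathrm H(D_i)$ contains an $i$-monic class.*

*Proof.* Write $u=u_i$ and $y=y_i$. The quotient $T_{i-1}/T_i^+T_{i-1}$ is a divided power algebra $\Gamma[z]$ with zero differential, where $z^{(a)}$ is the image of $y^{(qa)}$. Its dual is the subalgebra $k[Y_i^q]$ of $\operatorname{Sym}W/(Y_1^q,\dots,Y_{i-1}^q)$. So $G$ acts trivially on $\Gamma[z]$, by (1). Consequently
$$\chi:D_{i-1}\longrightarrow\Gamma[z],\qquad t\otimes h\longmapsto\bar t\,\varepsilon(h)$$
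is a map of augmented dg algebras. Its restriction to $D_i$ is the augmentation.

Compute cohomology with the dual of the reduced bar construction, whose product is dual to deconcatenation. For $n\ge0$, define a cochain $w_n$ on $D_{i-1}$, supported on words of length one, by
$$w_n([a])=\text{the coefficient of }z^{(p^n)}\text{ in }\chi(a).$$
Since $\binom{p^n}{j}=0$ in $k$ for $0<j<p^n$, this functional vanishes on products of two elements of the augmentation ideal. It also vanishes on boundaries. Hence **$w_n$ is a cocycle, and it restricts to the zero cochain on $D_i$.**

By the chain condition, some $[w_n]$ lies in the two-sided ideal generated by the $[w_m]$ with $m<n$. So there are homogeneous cocycles $a_s,b_s$, indices $m_s<n$, and a homogeneous cochain $c$ such that
$$w_n=\sum_s a_s\,w_{m_s}\,b_s+dc.\tag{3}$$
Restricting (3) to $D_i$ shows that $c|_{D_i}$ is a cocycle. Let $\eta$ be its class, which is even and of positive degree. We show that $\eta$ is $i$-monic.

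Let $\omega_N=[u|\cdots|u]$, with $N\ge1$ entries. This is a cycle in the bar construction of $\Lambda(u)$. In the bar construction of $D_{i-1}$, put
$$\xi_N=\sum_{j=0}^{N-1}\pm\,[\,y^{(N-j)}|\underbrace{u|\cdots|u}_{j}\,].$$
Since $u^2=0$, the boundary of the $j$-th summand has at most two terms. One comes from $\partial y^{(N-j)}=uy^{(N-j-1)}$. The other, present when $j\geq1$, comes from multiplying the first two entries. Choose the signs successively so that consecutive terms cancel. Then
$$\partial\xi_N=\pm\,\omega_N .$$
In particular, every cocycle on $D_{i-1}$ vanishes on every $\omega_j$ with $j\ge1$.

Now evaluate (3) on $\xi_N$ with $N=qp^n$. The left side is $\pm1$.

Consider a product $a_sw_{m_s}b_s$. Since $w_{m_s}([u])=0$, a nonzero contribution requires $w_{m_s}$ to be evaluated on the first letter of a word. That letter must be $y^{(qp^{m_s})}$. Then $b_s$ is evaluated on $\omega_j$ with $j=N-qp^{m_s}>0$, which gives zero.

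So all the products vanish on $\xi_N$, and $c(\omega_N)=\pm\,dc(\xi_N)=\pm1$. Therefore $\eta$ restricts nontrivially to $\Lambda(u)$. ∎

**Lemma 6.** *Suppose $\mathrm H(D_j)$ contains a $j$-monic class $\eta_j$ for each $1\le j\le i$. Then $\mathrm H(D_i)$ satisfies the ascending chain condition on homogeneous two-sided ideals.*

*Proof.* We have $D_0=T\otimes_{T_i}D_i$, so $D_0$ is semifree as a right $D_i$-module. Put $F=D_0\otimes_{D_i}k$. Since $D_0\to L$ is a quasi-isomorphism, we may regard $F$ as an object of the derived category of $L$. By adjunction,
$$\operatorname{Ext}^*_L(F,k)=\mathrm H(D_i).$$
Here $\mathrm H(L)=\mathrm H(D_0)$ acts by left multiplication. Restrict the $\eta_j$ to $D_i$ and apply $D_0\otimes^{\mathbf L}_{D_i}-$. This gives self-maps of $F$ that act on $\mathrm H(D_i)$ by right multiplication.

For any dg $D_i$-module $X$, there are natural quasi-isomorphisms of complexes
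$$D_0\otimes^{\mathbf L}_{D_i}X\simeq T\otimes^{\mathbf L}_{T_i}X\simeq k\otimes^{\mathbf L}_{T_i}X.$$
Thus the graded dual of $H_*(F)$ is $\mathrm H(T_i)=k[Y_1^q,\dots,Y_i^q]$. The class $\eta_j$ acts on it by multiplication by its restriction $f_j$.

Each $f_j$ is homogeneous, lies in $k[Y_1^q,\dots,Y_j^q]$, and contains a pure power of $Y_j$. So $f_1,\dots,f_i$ have no common zero other than the origin. Hence $\mathrm H(T_i)$ is finite over $k[f_1,\dots,f_i]$, and Lemma 1 applies. ∎

### 3.5. End of the proof of Theorem 4

The ring $\mathrm H(D_0)=\mathrm H(L)$ is noetherian. Applying Lemmas 5 and 6 alternately, we obtain an $i$-monic class $\eta_i$ for each $i\le d$. Restrict these classes to $D_d$, and then to $H$ and to $E$. As in Lemma 6, $\mathrm H(E)=k[Y_1,\dots,Y_d]$ is finite over $k[\eta_1,\dots,\eta_d]$.

By (L1), the dg $E$-module $E\otimes_Kk$ has finite-dimensional homology. Since $H_0(E)$ is local, truncation shows that this module is a finite iterated extension of shifts of $k$. Hence
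$$\mathrm H(K)=\operatorname{Ext}^*_E(E\otimes_Kk,k)$$
is finite over $\mathrm H(E)$, and so over $k[\eta_1,\dots,\eta_d]$.

As $K$ is local, the same holds for $\operatorname{Ext}_K^*(M,k)$, for every finite-dimensional $M$. Lemma 2 completes the proof. ∎

## 4. Proof of Theorem A

We use induction on $\dim K$. Suppose some Hopf subalgebra $K'$ with $k\subsetneq K'\subsetneq K$ is normal in $H$. Both $K/\!\!/K'\subset H/\!\!/K'$ and $K'\subset H$ inherit the hypothesis on $K$, so two applications of the inductive hypothesis finish the proof. We may therefore assume that **$K\neq k$ is minimal among nontrivial normal Hopf subalgebras.**

When $K$ is commutative, let $K^p$ denote its Hopf subalgebra of $p$-th powers. If $K^p=K$, then $K$ is reduced, hence semisimple, and Lemma 2 applies. If $K^p=k$, then $a^p=0$ for all $a\in K^+$, so $K$ is local.

**The central case.** Here $K^p$ is normal, so we may assume that $K$ is local. Apply Theorem 4 with $G$ trivial, using Lemma 3(1).

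**The case of a normal subgroup $K=kN$.** The hypothesis that $\triangleright$ is a coalgebra map reads
$$h_1a_1S(h_3)\otimes h_2\triangleright a_2=h_1a_1S(h_2)\otimes h_3\triangleright a_2 .$$
Cancel $h_1$ and $a_1$ by convolution with the antipode, and apply $S^{-1}$ to the first factor. This gives
$$h_2\otimes h_1\triangleright a=h_1\otimes h_2\triangleright a .$$

So the matrix coefficients of the $H$-module $K$ are central in $H^*$. They generate a central Hopf subalgebra $\mathcal O(G)\subset H^*$. Dually, the adjoint action factors through a cocentral surjection $\pi:H\to kG$, where $G$ is a finite group scheme acting faithfully on $N$ by automorphisms. The restriction $\pi|_K$ is induced by the conjugation homomorphism $N\to G$, whose kernel is the centre $Z(N)$.

A Hopf subalgebra of $K$ is normal in $H$ exactly when it is $G$-stable. Since $Z(N)$ is $G$-stable, minimality leaves two cases.

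*Case $Z(N)=1$.* Then $N$ embeds in $G$. By [FS], $kG$ has fgc. By (F3), each $\operatorname{Ext}^*_K(M,k)$ is finite over $\mathrm H(kG)$. Pull back generators of the even part of $\mathrm H(kG)$ along $\pi$, and apply Lemma 2.

*Case $N$ commutative.* Then $\pi|_K=\varepsilon$. The subalgebra $K^p$ is $G$-stable, because the coaction $K\to K\otimes\mathcal O(G)$ is a map of commutative algebras. So we may assume $K^p=k$.

The space $V$ of primitive elements of $K$ is also $G$-stable. If $V\ne0$, it generates $K$ by minimality, and so $K=\operatorname{Sym}(V)/(v^p)$. If $V=0$, then $N$ is constant, and $K^p=k$ forces it to be an elementary abelian $p$-group. In both cases $K$ is $G$-linear by Lemma 3, and Theorem 4 applies. ∎

## 5. Proof of Theorem B

**Lemma 7.** *Let $B\neq k$ be biconnected, with augmentation ideal $J$ and space of primitive elements $P(B)$. There is a largest $m\geq1$ such that $V=P(B)\cap J^m$ is nonzero. The space $V$ is central, and $v^p=0$ for all $v\in V$.*

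*Proof.* Since $B^*$ is local, $B$ is a connected coalgebra, so $P(B)\neq0$. Since $J$ is nilpotent, $m$ exists.

Let $B_n$ be the coradical filtration. For $b\in B_n\cap J$ we have
$$\Delta b-b\otimes1-1\otimes b\in B_{n-1}\otimes B_{n-1}.$$
So if $v\in V$ commutes with $B_{n-1}$, then $[v,b]$ is primitive. It lies in $J^{m+1}$, so it is zero. By induction on $n$, $v$ is central. Finally, $v^p$ is primitive and lies in $J^{pm}$, so it is zero. ∎

**Parts 1 and 2.** We use induction on $\dim B$; the case $B=k$ is the hypothesis on $L$. The algebra $L$ preserves $J$ and $P(B)$, hence also $V$. Let $K$ be the cocommutative Hopf subalgebra generated by $V$.

The adjoint action of $B\#L$ on $K$ is $(bl)\triangleright a=\varepsilon(b)\,l\cdot a$. So $K$ is a normal subgroup. The quotient is $(B/\!\!/K)\#L$, and $B/\!\!/K$ is biconnected. Theorem A proves part 2. Taking $L=k$ gives the first sentence of part 1.

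Now let $B$ be graded connected with the Koszul sign rule, and let $p$ be odd. The proof of Lemma 7, with graded commutators, gives a nonzero homogeneous central primitive element $x$. It generates $k[x]/(x^p)$ if it is even, and $\Lambda(x)$ if it is odd. By the Milnor–Moore theorem, $B$ is free over this subalgebra. The quotient is again graded connected. Apply Theorem 4 with $G$ trivial, and induct. For $p=2$ there are no signs.

**Part 3.** As a coalgebra, $D(B)$ is a tensor product of two connected coalgebras, so $D(B)^*$ is local. By part 1, it suffices to show that $D(B)$ is local. Equivalently, we show that every nonzero finite-dimensional Yetter–Drinfeld module $M$ contains a nonzero vector that is both invariant and coinvariant.

We use induction on $\dim B$. Choose $0\ne x\in V$, and put $K=k[x]$ and $\bar B=B/\!\!/K$. The coaction satisfies
$$\delta(hm)=h_1m_{-1}S(h_3)\otimes h_2m_0.$$
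Since $x$ is central and primitive, it acts on $M$ by a Yetter–Drinfeld endomorphism, which is nilpotent. Replacing $M$ by its kernel, we may assume $xM=0$.

Then $M$ is a Yetter–Drinfeld module over $\bar B$. By induction, the space $M_0$ of vectors that are invariant and coinvariant for $\bar B$ is nonzero.

The $\bar B$-coinvariants form a $K$-comodule. For $m\in M_0$, the invariance of $m$ and the centrality of $K$ give
$$m_{-1}\otimes hm_0=S(h_1)(h_2m)_{-1}h_3\otimes(h_2m)_0=\varepsilon(h)\,m_{-1}\otimes m_0 .$$
So $M_0$ is a $K$-subcomodule. Since $K$ is connected, $M_0$ contains a nonzero coinvariant vector, as required.

**Part 4.** Let $(H,R)$ be local and quasitriangular. If $R=1\otimes1$, then $H$ is cocommutative and [FS] applies. Otherwise we construct a nonzero central primitive element $z$. Then $H/\!\!/k[z]$ is local and quasitriangular of smaller dimension, and Theorem A concludes the proof by induction.

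By Radford [Ra], the two legs of $R=R^1\otimes R^2$ span Hopf subalgebras $H_+$ and $H_-$. These are dual to each other up to opposites, and $H_R=H_+H_-$ is a Hopf subalgebra. Both $H_\pm$ are local, so both are connected coalgebras. Hence $H_R\neq k$ is biconnected. By Lemma 7, it contains a primitive element $x\ne0$ that commutes with $H_R$.

Define $\Theta(a\otimes b)=aS(R^2)\otimes R^1\triangleright b$. This map is bijective, with inverse $a\otimes b\mapsto aR^2\otimes R^1\triangleright b$. Consider Majid's transmuted coproduct $\underline\Delta=\Theta\Delta$ [Ma]. It is linear for the adjoint action, since $R\Delta=\Delta^{\rm op}R$ gives
$$\underline\Delta(g\triangleright h)=g_1h_1S(R^2g_3)\otimes(R^1g_2)\triangleright h_2=g_1\triangleright\big(h_1S(R^2)\big)\otimes g_2\triangleright(R^1\triangleright h_2).$$
So $X=\{h:\underline\Delta h=h\otimes1+1\otimes h\}$ is an $H$-submodule.

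If $h$ commutes with $H_R$, then $\Theta$ fixes $h\otimes1+1\otimes h$. Such an $h$ therefore lies in $X$ exactly when it is primitive. In particular $x\in X$, so $X\ne0$. Since $H$ is local, $X$ contains an invariant vector $z\neq0$. This $z$ is central, and hence primitive. ∎

## 6. Proof of Theorem C

We use Negron's theorem [Ne]: *for every finite group scheme $\Sigma$, the Drinfeld double $D(\Sigma)=\mathcal O(\Sigma)\#k\Sigma$ has fgc.* Here $\Sigma$ acts on $\mathcal O(\Sigma)$ by conjugation. The adjunction at the end of the next proof follows Negron and Plavnik [NP].

**Proposition 8.** *Let $N$ be an infinitesimal group scheme, and let a finite group scheme $G$ act by algebra automorphisms on $A=M_n(\mathcal O(N))$. For all finite-dimensional $A\#kG$-modules $X$ and $X'$, the right $\operatorname{Ext}^*_{A\#kG}(X,X)$-module $\operatorname{Ext}^*_{A\#kG}(X,X')$ is noetherian.*

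*Proof.* Put $K=\mathcal O(N)$, the centre of $A$. Left translation of the matrix entries embeds $N$ in the affine algebraic group scheme $\operatorname{Aut}(A)$. Choose a Frobenius kernel $\operatorname{Aut}(A)_{(r)}$ that contains $N$. It is finite and normal in $\operatorname{Aut}(A)$. So
$$\Sigma=\operatorname{Aut}(A)_{(r)}\rtimes G$$
is a finite group scheme. It acts on $A$, and therefore on $\operatorname{Spec}K=N$.

The orbit map $\Sigma\to N$ of the closed point commutes with left translation by $N$. It is thus isomorphic to a projection from a product, and so it is flat.

By Negron's theorem and (F3), the Hopf subalgebra $H'=\mathcal O(\Sigma)\#kG$ of $D(\Sigma)$ has fgc. Define
$$\rho:A\to\mathcal O(\Sigma)\otimes A,\qquad \rho(a)(\sigma)=\sigma^{-1}a.$$
This is a $G$-equivariant algebra map. For an $H'$-module $Y$, let $\Phi(Y)=Y\otimes X$, with $A$ acting through $\rho$ and $G$ acting diagonally. Then $\Phi$ is an exact functor to $A\#kG$-modules, and $\Phi(k)=X$.

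We claim that $\Phi(H')$ is projective. Filter $X$ by $K$-submodules with quotients $k$. This filters the $K$-module $Z=\mathcal O(\Sigma)\otimes X$ by copies of $\mathcal O(\Sigma)$, on which $K$ acts through the orbit map. By flatness, $Z$ is free over $K$, and hence projective over $A$. Now $\Phi(H')\cong Z\otimes kG$, and the functor
$$\operatorname{Hom}_{A\#kG}(Z\otimes kG,-)=\operatorname{Hom}_A(Z,-)$$
is exact. This proves the claim.

So $\Phi$ has the exact right adjoint $\Psi=\operatorname{Hom}_{A\#kG}(\Phi(H'),-)$, and
$$\operatorname{Ext}^*_{A\#kG}(X,X')=\operatorname{Ext}^*_{H'}(k,\Psi X').$$
This module is noetherian over $\mathrm H(H')$. That ring acts through the homomorphism $\Phi:\mathrm H(H')\to\operatorname{Ext}^*_{A\#kG}(X,X)$, which proves the proposition. ∎

*Proof of Theorem C.* Write $H/\!\!/K=kG$. Since $K$ is commutative, the adjoint action makes $K$ a $G$-algebra. For large $r$, the Hopf subalgebra $K^{p^r}$ is semisimple. It is $G$-stable, hence normal in $H$. By Lemma 2 we may divide it out. So we may assume $K=\mathcal O(N)$ with $N$ infinitesimal.

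For $H$-modules $M$ and $M'$, the space $\operatorname{Hom}_K(M,M')=\operatorname{Hom}_k(M,M')^K$ is a $G$-module, and composition is equivariant. In particular
$$\Lambda=\operatorname{End}_K(H)\cong M_n(K),\qquad n=\dim kG,$$
is a $G$-algebra.

The functor $M\mapsto\operatorname{Hom}_K(H,M)$ is an equivalence from $H$-modules to $G$-equivariant right $\Lambda$-modules. Its inverse is $X\mapsto X\otimes_\Lambda H$, with the diagonal action of $H$. Indeed, the unit and counit are the usual Morita isomorphisms for the free $K$-module $H$, and they are equivariant.

Thus $H$ is Morita equivalent to $\Lambda^{\rm op}\#kG$, where $\Lambda^{\rm op}\cong M_n(\mathcal O(N))$. By Proposition 8, $\operatorname{Ext}^*_H(k,M)$ is a noetherian $\mathrm H(H)$-module for every finite-dimensional $M$. So $H$ has fgc. ∎
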